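\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\ez}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\Ent}{Ent}

\title{Local statistics and Gibbs states of planar solid-on-solid models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study integer-valued height functions on $\Z^2$ with a finite, even, convex
potential, such as the solid-on-solid and discrete Gaussian models at any
temperature. We prove that boundary values within $o(N)$ of an affine function on
a box of size $N$ force the gradient near the center to converge to the
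translation invariant gradient Gibbs measure of the same slope. This holds at
every slope, rough or smooth. We deduce a Liouville theorem for gradient Gibbs
measures and an Aizenman--Higuchi theorem: every Gibbs measure of sublinear
growth is translation invariant.
\end{abstract}

\maketitle

\section{Introduction}

Let $V:\Z\to\R$ be even, convex and nonconstant. Put $B_N=[-N,N]^2\cap\Z^2$ and
$\partial B_N=B_N\setminus B_{N-1}$. The random surface with boundary values
$b:\partial B_N\to\Z$ is the probability measure
\begin{equation}\label{model}
P_N^b(\phi)=\frac1{Z^b_{B_N}}\exp\Big(-\sum_{e\subset B_N}V(\nabla\phi(e))\Big)
\end{equation}
on the functions $\phi:B_N\to\Z$ which equal $b$ on $\partial B_N$. The sum runs
over nearest neighbor edges $e=xy$, and $\nabla\phi(xy)=\phi(y)-\phi(x)$. The
solid-on-solid model is $V(k)=\beta|k|$ and the discrete Gaussian model is
$V(k)=\beta k^2$, with $\beta>0$. A \emph{Gibbs measure} is a law on functions
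$\Z^2\to\Z$ whose conditional law in each $B_N$, given the values off $B_{N-1}$,
is \eqref{model}. A \emph{gradient Gibbs measure} is defined in the same way for
functions modulo constants. For each $p\in\R^2$, Sheffield \cite{S} constructed a
canonical translation invariant gradient Gibbs measure $\mu_p$ with mean gradient
$p$; see Theorem \ref{sheffield} below.

Our main result says that the macroscopic slope of the boundary values determines
the microscopic law of the surface.

\begin{thm}\label{main}
Let $p\in\R^2$, $r\ge1$ and $\delta>0$. There are $\ez>0$ and $N_0$ with the
following property. If $N\ge N_0$ and
\begin{equation}\label{flat}
\max_{x\in\partial B_N}|b(x)-p\cdot x-a|\le\ez N\quad\text{for some }a\in\R,
\end{equation}
then the laws of $\nabla\phi$ in $B_r$ under $P_N^b$ and under $\mu_p$ are at
total variation distance at most $\delta$.
\end{thm}

Nothing is assumed about the temperature, the slope, or the increments of $b$.
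In infinite volume we obtain the following Liouville theorem.

\begin{thm}\label{liouville}
Let $\nu$ be a gradient Gibbs measure and $p\in\R^2$. If
\begin{equation}\label{growth}
\liminf_{N\to\infty}\frac1N\max_{x\in\partial B_N}|\phi(x)-\phi(0)-p\cdot x|=0
\end{equation}
almost surely, then $\nu=\mu_p$. If \eqref{growth} holds almost surely for some
$p$ depending on $\phi$, then $\nu$ is a mixture of the measures $\mu_p$.
\end{thm}

For the heights themselves this gives an Aizenman--Higuchi theorem. We write
$\lambda+k$ for the law of $\phi+k$ when $\phi$ has law $\lambda$.

\begin{thm}\label{AH}
Let $\mathcal G$ be the set of Gibbs measures which satisfy \eqref{growth} almost
surely with $p=0$. Either $\mathcal G$ is empty, or it consists of the mixtures of
the measures $\lambda+k$, $k\in\Z$, for a single translation invariant extremal
Gibbs measure $\lambda$.
\end{thm}

\begin{rem}
(i) Some growth condition is needed. In the discrete Gaussian model, adding the
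harmonic function $x_1x_2$ to a sample of $\mu_0$ gives a gradient Gibbs measure
which is not translation invariant.

(ii) The dimension matters. On $\Z^3$, at low temperature and slope $(0,0,s)$
with $s\notin\Z$, the steps of the surface are rigid, and there are several
extremal gradient Gibbs measures with this asymptotic slope \cite{AGP}.

(iii) We do not know whether \eqref{growth} can be replaced by $\phi(x)=O(|x|)$
in the second part of Theorem \ref{liouville}.
\end{rem}

Aizenman \cite{Ai} and Higuchi \cite{H} proved that all Gibbs measures of the
planar Ising model are translation invariant; see also \cite{GH,CV}. For random
surfaces, the translation invariant states were classified by Funaki and Spohn
\cite{FS} for real heights and uniformly convex potentials, and by Sheffield
\cite{S} for general convex potentials. Lammers and Ott \cite{LO} used the latter
theory to prove delocalization for the solid-on-solid model. Sheffield's large
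deviation principle also describes local statistics averaged over a macroscopic
region. Such averages do not detect a defect confined to a curve, for instance a
step pinned at the origin.

For tilings, Cohn, Kenyon and Propp \cite[Conjecture 13.5]{CKP} predicted that
the slope of the limit shape determines the local statistics at a given point.
Aggarwal \cite{Ag} proved this for lozenges, using the exact solvability of the
model and the regularity of its surface tension. For real heights with a
uniformly convex potential, the influence of the boundary can be controlled by
uniform ellipticity, as in Miller \cite{M}. Laslier and Lubetzky \cite{LL}
analyzed the tilted solid-on-solid model at low temperature, with periodic
boundary conditions and an added potential, by comparing it with tilings. None of
these tools applies to \eqref{model} at a general temperature. To our knowledge,
Theorems \ref{main}--\ref{AH} are new in this generality already for the
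solid-on-solid and discrete Gaussian models.

To prove Theorem \ref{main} we compare $\phi$ with an independent sample $\psi$
of $\mu_q$, where $q$ runs over a small circle around $p$. If the theorem fails,
cluster swapping \cite{S} produces two long arms near the origin, one on each
side of a level line of $\phi-\psi$. A Cauchy--Schwarz inequality (Lemma
\ref{CS}) shows that both arms reach $\partial B_N$. Strict convexity of the
surface tension prevents the upper arm from staying in a thin strip (Lemma
\ref{thin}), so it connects to the side of the box in the direction $p-q$. When
$q$ goes once around the circle, this arm has to unwind, and the FKG inequality
then makes it surround the lower arm (Proposition \ref{rotation}). This is the
contradiction.

The use of a superlevel component trapped in a thin strip comes from the planar
regularity theory of Savin \cite{Sa} and De Silva and Savin \cite{DS}. Here we
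exclude such components by means of a divergence free flux, constructed in
Section 4, and need no smoothness of the surface tension. The last step is
related to the arguments of Zhang and Sheffield against coexistence in planar
percolation; see \cite{S,DRT,GH}.

Theorem \ref{main} also gives the analogue of the Cohn--Kenyon--Propp prediction
at every point of differentiability of a limit shape, including points of facets.

\begin{cor}\label{shape}
Let $D\subset\R^2$ be bounded and open. Let $\phi_N$ be the random surface with
potential $V$ and arbitrary boundary values on a finite set whose interior
contains $ND\cap\Z^2$. Suppose that
$\max_{x\in ND\cap\Z^2}|\phi_N(x)/N-\Phi(x/N)|\to0$ in probability. If $\Phi$ is
differentiable at $z\in D$ and $x_N/N\to z$, then the law of
$\nabla\phi_N(x_N+\cdot)$ converges locally to $\mu_{D\Phi(z)}$.
\end{cor}

We end with some conventions. The letter $C$ denotes constants which do not
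depend on $N$ and may change between lines. Paths and components refer to nearest
neighbor adjacency. For a lattice rectangle $Q$ we define $\partial Q$ and
$Z_Q^b$ as for $B_N$. We normalize $V(0)=0$, so that $V(k)\ge\gamma_0|k|-C$ for
some $\gamma_0>0$. We set $w=e^{-V}$ and $\ell_p(x)=\lfloor p\cdot x\rfloor$.
Boundary values $b_N$ are called \emph{$p$-flat} if
$\max_{\partial B_N}|b_N(x)-p\cdot x|=o(N)$, where $N$ may run through a
subsequence.

\section{Clusters of a pair of surfaces}

A \emph{cylinder} is an event given by finitely many inequalities
$\phi(y)-\phi(x)\ge k$. We use the following standard facts; see \cite{G} and
\cite[Chapters 3 and 8]{S}.
\begin{enumerate}
\item[(P1)] $P_N^b$ is stochastically increasing in $b$.
\item[(P2)] $P_N^b$ is positively associated. For each $x$, so is the law of
$\phi-\phi(x)$ conditioned on a cylinder. Indeed, these laws have the weight
\eqref{model} on a set of functions closed under maxima and minima, so the FKG
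lattice condition holds.
\item[(P3)] The laws of $\phi(y)$ and of $\phi(y)-\phi(x)$ under $P_N^b$ are
log-concave. (This also follows from Lemma \ref{PL} with $n=2$.)
\item[(P4)] If $\nu$ is a Gibbs or gradient Gibbs measure, then $P_N^\phi$
converges locally for $\nu$-almost every $\phi$, and $\nu$ is the average of the
limits. If $\nu$ is extremal, it is tail trivial and the limit is $\nu$. Hence
extremal measures inherit (P2) and (P3).
\end{enumerate}

The next theorem collects results of Sheffield \cite[Chapters 2--4, 6, 8 and
9]{S}, in whose terminology $V$ is an isotropic simply attractive potential.
The specific free energy is his functional on translation invariant gradient
measures; we need only the stated properties.

\begin{thm}\label{sheffield}
The surface tension
$\sigma(p)=-\lim_{n\to\infty}|B_n|^{-1}\log Z_{B_n}^{\ell_p}$ exists and is
strictly convex on $\R^2$. The sublevel sets of the specific free energy are
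compact for local convergence. Among measures with mean gradient $p$ its minimum
is $\sigma(p)$, and it is attained by a unique measure $\mu_p$. This is an
extremal gradient Gibbs measure.
\end{thm}

Comparing with slightly smaller and larger squares shows that
$\log Z_Q^{\ell_p}=-|Q|\sigma(p)+o(|Q|)$ for large squares $Q$, uniformly in
their position.

\begin{lem}\label{cont}
The map $q\mapsto\mu_q$ is continuous. Under $\mu_q$,
$$N^{-1}\max_{x\in B_N}|\psi(x)-\psi(0)-q\cdot x|\to0$$
in probability, locally uniformly in $q$. If $b_N$ is $p$-flat, then
$N^{-1}\max_{B_N}|\phi(x)-p\cdot x|\to0$ in probability under $P_N^{b_N}$.
\end{lem}

\begin{proof}
For bounded $q$ the measures $\mu_q$ lie in a compact set. Their edge increments
are tight and log-concave, so they have uniformly bounded fourth moments. A limit
point of $\mu_{q'}$ as $q'\to q$ therefore has mean gradient $q$ and specific
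free energy at most $\sigma(q)$, and so equals $\mu_q$.

Put $\chi(x)=\psi(x)-\psi(0)-q\cdot x$. Since
$\mu_q(|\chi(x)-\chi(y)|^4)\le C|x-y|^4$, Kolmogorov's criterion shows that the
piecewise linear interpolations of $\chi(N\cdot)/N$ are tight in $C([-1,1]^2)$.
The measure $\mu_q$ is mixing. So, given $\ez>0$, the ergodic theorem provides
$m$ with $\mu_q(|\chi(m\mathbf e_i)|)<\ez m$ for $i=1,2$. This persists for
nearby $q$, and by stationarity it gives $\mu_q(|\chi(x)|)\le2\ez|x|+Cm$. The
second assertion follows. Consequently the third holds for some $p$-flat
sequence, and by (P1) it holds for all.
\end{proof}

We now recall Sheffield's cluster swapping in a convenient form. Let $\phi,\psi$
be independent surfaces and $\zeta=\phi-\psi$. Every product measure below is
understood to include independent variables $u_e$, uniform on $(0,1)$. For an
edge $e$ with $s=\nabla(\phi+\psi)(e)$, put
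$$g_e(d)=w\Big(\frac{s+d}2\Big)\,w\Big(\frac{s-d}2\Big)\quad(d\equiv s\bmod2),
\qquad t_e=u_e\,g_e(\nabla\zeta(e)).$$
By convexity $g_e$ is even and nonincreasing in $|d|$. Given the boundary values
in a box, the triple $(\phi,\psi,t)$ is uniformly distributed on the set
\begin{equation}\label{uniform}
\{0<t_e<g_e(\nabla\zeta(e))\ \text{for all }e\}.
\end{equation}
For $c\in\Z$, we call $e=xy$ a \emph{$c$-bond} if
$$t_e\ge g_e(|\zeta(x)-c|+|\zeta(y)-c|).$$
The components of the graph of $c$-bonds, including isolated vertices, are the
\emph{$c$-clusters}. A $c$-bond lies in $\{\zeta>c\}$ or in $\{\zeta<c\}$, and
we call bonds and clusters \emph{upper} or \emph{lower} accordingly. With
$V''(k)=V(k+1)+V(k-1)-2V(k)\ge0$, the edge $xy$ is an upper $c$-bond exactly when
\begin{equation}\label{monotone}
-\log u_{xy}\le\sum_{\psi(x)+c\le i<\phi(x)}\ \sum_{\psi(y)+c\le j<\phi(y)}V''(j-i).
\end{equation}
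This event is increasing in $\phi$ and $u$, and decreasing in $\psi$ and $c$.
Exchanging $\phi$ and $\psi$ exchanges upper $c$-bonds with lower $(-c)$-bonds.

To \emph{swap} a union of $c$-clusters is to replace $(\phi,\psi)$ on it by
$(\psi+c,\phi-c)$, keeping $t$. This preserves $\phi+\psi$, $|\zeta-c|$, the
$c$-bonds and the constraints \eqref{uniform}. Hence an injective map which swaps
finitely many finite clusters away from the boundary preserves probability. For
gradient measures, $c$ is always specified relative to the values of $\zeta$. We
write $C_k(x)$ for the $(\zeta(x)-k)$-cluster of $x$.

\begin{lem}\label{CS}
Let $\nu,\nu'$ be laws of $\nabla\phi$ under mixtures of the measures $P_N^b$.
For every family $\mathcal K$ of subsets of $B_{N-1}$,
$$(\nu\otimes\nu')(C_k(x)\in\mathcal K)^2\le(\nu'\otimes\nu')(C_k(x)\in\mathcal K).$$
\end{lem}

\begin{proof}
Normalize $\phi(x)=k$ and $\psi(x)=0$, so that the level is $0$, and fix
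$K\in\mathcal K$ containing $x$. By the Gibbs property, $\nu(\nabla\phi)$ is the
product of the weights of the edges meeting $K$ and of a function
$m_\nu(\phi|_{B_N\setminus K})$ which is invariant under adding constants.

The event $C_k(x)=K$ says that the $0$-bonds inside $K$ connect $K$, and that no
edge $yz$ with $y\in K$, $z\notin K$ is a $0$-bond. Fix $\phi$ and $\psi$ on $K$.
For such an edge put $a=w(\cdot-\phi(y))$ and $a'=w(\cdot-\psi(y))$. Its weight,
multiplied by the probability that it is not a bond, is
$$g_{yz}(|\zeta(y)|+|\zeta(z)|)
=\min\{a(\phi(z))a'(\psi(z)),\,a'(\phi(z))a(\psi(z))\}
=\int_0^\infty h_s(\phi(z))h_s(\psi(z))\,ds,$$
where $h_s=a'\mathbf 1_{\{a>sa'\}}$. Use one variable $s$ for each edge leaving
$K$, and let $F_\nu$ be the sum of $m_\nu\prod_{yz}h_{s_{yz}}(\phi(z))$ over
$\phi|_{B_N\setminus K}$. Then
$$(\nu\otimes\nu')(C_k(x)\in\mathcal K)=\int F_\nu F_{\nu'}\,d\rho,$$
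where $\rho$ is a positive measure on the data $(K,\phi|_K,\psi|_K,(s_{yz}))$
which does not depend on $\nu,\nu'$. Apply the Cauchy--Schwarz inequality and
note that $\int F_\nu^2\,d\rho\le1$.
\end{proof}

The two remaining ingredients are proved in Section 5. The first one bounds the
right hand side in Lemma \ref{CS}.

\begin{lem}\label{contour}
Almost surely under $\mu_p\otimes\mu_p$, for every $c$, the complement of each
infinite $c$-cluster has only finite components.
\end{lem}

The second one concerns surfaces of different slopes.

\begin{lem}\label{thin}
Let $p\ne q$, $v=(p-q)/|p-q|$ and $\ez_N\to0$. Let $b_N$ be $p$-flat and $b_N'$
be $q$-flat. Consider the event that, for some $c$, a component of $\{\zeta>c\}$
joins $B_{N/10}$ to $\partial B_N$ and is contained in
$\{|v\cdot x|\le\ez_NN\}$. Its probability under $P_N^{b_N}\otimes P_N^{b_N'}$
tends to zero.
\end{lem}

\section{Proofs of main results}

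Until the end of the proof of Theorem \ref{main}, $b_N$ is $p$-flat and $\nu_N$
is the law of $\nabla\phi$ under $P_N^{b_N}$. Given vertices $x^+\ne x^-$ and an
integer $k\ge0$, put $c=\zeta(x^-)+k$ and
$$\mathcal A_N=\{x^+\text{ is joined to }\partial B_N\text{ in }\{\zeta>c\},
\text{ and }x^-\text{ is joined to }\partial B_N\text{ in }\{\zeta\le c\}\}.$$

\begin{prop}\label{rotation}
Let $\eta>0$. Let $\mathcal O=\mathcal O_1\times\mathcal O_2$ be a product of
nonempty cylinders with $\liminf\nu_N(\mathcal O_1)>0$. For every large $N$ there
is $q$ with $|q-p|=\eta$ and
$(\nu_N\otimes\mu_q)(\mathcal A_N\mid\mathcal O)\le0.99$.
\end{prop}

\begin{proof}
For $\theta\in\R$ let $v_\theta=(\cos\theta,\sin\theta)$,
$q_\theta=p-\eta v_\theta$ and
$\mathbb P_\theta=(\nu_N\otimes\mu_{q_\theta})(\cdot\mid\mathcal O)$. Since $V$
is finite, $\mu_{q_\theta}(\mathcal O_2)$ is positive. By continuity the
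probability of $\mathcal O$ is bounded below, uniformly in $\theta$ and in
large $N$.

By Lemma \ref{cont} there is $\ez_N\to0$ such that, with probability tending to
one uniformly in $\theta$,
\begin{equation}\label{half}
\{v_\theta\cdot x\ge\ez_NN\}\subset\{\zeta>c\}\subset\{v_\theta\cdot x>-\ez_NN\}
\quad\text{in }B_N.
\end{equation}
Let $\mathcal H_\theta$ be the event that \eqref{half} holds and that the event
of Lemma \ref{thin}, with $v=v_\theta$, does not occur. Then
$\inf_\theta\mathbb P_\theta(\mathcal H_\theta)\to1$. To see the uniformity, let
$\theta_N\to\theta$. For a suitable $\ez_N'\to0$, the strip for $v_{\theta_N}$
lies in $\{|v_\theta\cdot x|\le\ez_N'N\}$, and with probability tending to one
$\psi-\psi(0)$ is within $\ez_N'N$ of $q_\theta\cdot x$ on $\partial B_N$. Now
apply Lemma \ref{thin} to the worst such boundary values.

Fix a large $N$ with $\mathbb P_\theta(\mathcal H_\theta)\ge0.99$ for all
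$\theta$, and suppose that $\mathbb P_\theta(\mathcal A_N)>0.99$ for all
$\theta$. Let $z_\theta$ be a lattice point nearest to $Nv_\theta/2$. The left
hand set in \eqref{half} is connected. Hence on
$\mathcal A_N\cap\mathcal H_\theta$ there is a walk from $x^+$ to $z_\theta$ in
$\{\zeta>c\}$.

Any such walk avoids $x^-$. Continue $\arg(\cdot-x^-)$ along it, starting from a
fixed value at $x^+$. The final value is within $1$ of $\theta+2\pi m$ for a
unique integer $m$, which we call the index of the walk. Let $E_\theta$ be the
event that there is a walk of index $m\ge0$, and $E_\theta'$ the event that there
is one of index $m<0$. Two walks of different indices form a closed walk in
$\{\zeta>c\}$ which winds around $x^-$, and this is impossible on $\mathcal A_N$.
Both events are increasing in $\zeta-\zeta(x^-)$. So (P2) gives
$$\mathbb P_\theta(E_\theta)\,\mathbb P_\theta(E_\theta')\le0.01,
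\qquad\text{while}\qquad
\mathbb P_\theta(E_\theta)+\mathbb P_\theta(E_\theta')\ge0.98.$$
Thus $f(\theta)=\mathbb P_\theta(E_\theta)$ takes no value in $(0.1,0.88)$.

For $\theta'$ near $\theta$ we have $|z_{\theta'}-z_\theta|\le2$, so
$E_{\theta'}$ and $E_\theta$ coincide on $\mathcal H_\theta$. Also
$\mathbb P_{\theta'}\to\mathbb P_\theta$ in total variation on $B_N$. Hence
$\limsup_{\theta'\to\theta}|f(\theta')-f(\theta)|\le0.01$, and the set
$\{f\le0.1\}$ is both open and closed.

On $\mathcal A_N$ all walks have the index of a self-avoiding one, and there are
only finitely many self-avoiding walks in $B_N$. The index is therefore negative
when $\theta$ is large and positive when $-\theta$ is large. So
$f(\theta)\le0.01$ in the first case and $f(\theta)\ge0.98$ in the second. This
contradicts the connectedness of $\R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to prove that $\nu_N\to\mu_p$ locally for every $p$-flat sequence.

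\medskip\noindent\emph{Step 1. The sequence $\nu_N$ is tight.}
Otherwise there are neighbors $x^+,x^-$ and $a>0$ such that, for every $M$, the
cylinder $\mathcal O_1=\{\phi(x^+)-\phi(x^-)\ge5M\}$ has probability at least $a$
along a subsequence. Take $k=2M$, $\eta=1$ and the trivial cylinder
$\mathcal O_2$. Put $\Delta=\psi(x^+)-\psi(x^-)$.

On $\mathcal O\cap\{|\Delta|<M\}$ we have $\zeta(x^+)>c+2M$ and
$\zeta(x^-)=c-2M$. If $\mathcal A_N$ fails there, the $c$-cluster of $x^+$ or
that of $x^-$ misses $\partial B_N$. Swapping it increases $\Delta$ by at least
$2M$. Each of these two swaps is injective, since afterwards $c$ equals
$\zeta(x^-)+2M$ in the first case and $\zeta(x^-)-2M$ in the second. Therefore
$$(\nu_N\otimes\mu_q)(\mathcal O\setminus\mathcal A_N)\le3\mu_q(|\Delta|\ge M).$$
For large $M$ the right hand side is below $a/100$ whenever $|q-p|=1$. This
contradicts Proposition \ref{rotation}.

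We may thus assume that $\nu_N$ converges to a gradient Gibbs measure $\nu$. Put
$\pi=\nu\otimes\mu_p$.

\medskip\noindent\emph{Step 2. Almost surely under $\pi$, there is no $c$ with
both an infinite upper $c$-cluster and an infinite lower $(c+1)$-cluster.}
Suppose the contrary. Then there are $x^\pm$ and integers $k\ge0$, $k'\ge1$ for
which the following event $G$ has positive probability:
$\zeta(x^+)-k'=\zeta(x^-)+k=c$, and both
$$K^+=C_{k'}(x^+)\qquad\text{and}\qquad K^-=C_{-k-1}(x^-)$$
are infinite. Let $G_r\supset G$ be the same event, with both clusters only
required to meet $\partial B_r$. On $G_r$ we have $K^+\subset\{\zeta>c\}$ and
$K^-\subset\{\zeta\le c\}$.

By martingale convergence there is an event $\mathcal B$ with
$\pi(\mathcal B)>0$ and $\pi(G\mid\mathcal B)>0.999$ which prescribes, in some
box, both gradients, the $c$-bonds and the $(c+1)$-bonds. Let $\mathcal O$
prescribe just these gradients. It is a product of cylinders, and conditioning on
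$\mathcal B$ or on $\mathcal O$ gives the same law to $(\nabla\phi,\nabla\psi)$.

Let $\mathcal K^\pm$ consist of the sets $K\subset B_{N-1}$ which meet
$\partial B_r$ and for which $x^\mp$ is joined to $\partial B_r$ outside $K$. On
$G_r\setminus\mathcal A_N$ one of the two disjoint clusters misses
$\partial B_N$, so $K^+\in\mathcal K^+$ or $K^-\in\mathcal K^-$. By Lemma
\ref{CS},
\begin{equation}\label{loops}
(\nu_N\otimes\mu_q)(G_r\setminus\mathcal A_N)
\le(\mu_q\otimes\mu_q)(\mathcal J_r^+)^{1/2}
+(\mu_q\otimes\mu_q)(\mathcal J_r^-)^{1/2}.
\end{equation}
Here $\mathcal J_r^\pm$ is the local event that $K^\pm$, formed with the edges of
$B_r$ only, meets $\partial B_r$, and that $x^\mp$ is joined to $\partial B_r$
outside it. These events decrease in $r$. On their intersection $K^\pm$ is
infinite and, by compactness, an infinite path from $x^\mp$ avoids it. So
$(\mu_p\otimes\mu_p)(\mathcal J_r^\pm)\to0$ by Lemma \ref{contour}.

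Fix $r$ so that the right hand side of \eqref{loops} is below
$0.001\,\pi(\mathcal B)$ at $q=p$. As $N\to\infty$ and $q\to p$, the measures
$\nu_N\otimes\mu_q$ and $\mu_q\otimes\mu_q$ converge in total variation on every
fixed box. Hence, for small $\eta$ and all large $N$,
$$(\nu_N\otimes\mu_q)(\mathcal A_N\mid\mathcal O)
=(\nu_N\otimes\mu_q)(\mathcal A_N\mid\mathcal B)>0.99
\quad\text{whenever }|q-p|=\eta.$$
This contradicts Proposition \ref{rotation}.

\medskip\noindent\emph{Step 3. We have $\nu=\mu_p$.}
Define
\begin{equation}\label{levels}
\begin{aligned}
c^+&=\sup\{c:\text{there is an infinite upper }c\text{-cluster}\},\\
c^-&=\inf\{c:\text{there is an infinite lower }c\text{-cluster}\}.
\end{aligned}
\end{equation}
These levels are not affected by changes on a finite set. By Step 2 and the
monotonicity in $c$, almost surely $c^-=+\infty$, or $c^+=-\infty$, or both are
finite and $c^++1<c^-$. Fix $r$ and $M$. According to the first of these three
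cases which occurs, put
$$c=\zeta(0)+M,\qquad c=\zeta(0)-M,\qquad\text{or}\qquad c=c^++1.$$
On the event $\mathcal E_M=\{\max_{B_r}|\zeta-\zeta(0)|<M\}$ all $c$-clusters
meeting $B_r$ are finite. Swap them. This exchanges $\nabla\phi$ and $\nabla\psi$
in $B_r$. The map is injective, because the case is unchanged and afterwards $c$
equals $\zeta(0)-M$, $\zeta(0)+M$ or $c^++1$, respectively. Hence
$\nu(E)\le\mu_p(E)+1-\pi(\mathcal E_M)$ for every event $E$ depending on the
gradient in $B_r$. Letting $M\to\infty$ gives $\nu=\mu_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
By (P4), $P_N^\phi$ converges for almost every $\phi$, and $\nu$ is the average
of the limits. If $\phi$ satisfies \eqref{growth}, Theorem \ref{main} applied
along a subsequence identifies the limit as $\mu_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{AH}]
Almost every extremal component of a member of $\mathcal G$ belongs to
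$\mathcal G$. Let $\lambda\in\mathcal G$ be extremal. By Theorem \ref{liouville}
its gradient has law $\mu_0$. By (P3), $\phi(0)$ has a finite mean $m$, and the
backward martingale theorem gives
$$\phi(0)-m=\lim_{N\to\infty}\Big(\phi(0)-\int\phi'(0)\,dP_N^\phi(\phi')\Big).$$
The right hand side is a function $\Gamma(\nabla\phi)$ which does not depend on
$\lambda$. So $\lambda$ is determined by $m$, and the condition
$\Gamma+m\in\Z$ determines $m$ modulo $1$. Thus any two extremal members of
$\mathcal G$ differ by an integer constant. A translate of $\lambda$ has the same
gradient law, and it has the same $m$ since $\mu_0$ has mean gradient zero. Hence
it equals $\lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{shape}]
Put $p=D\Phi(z)$, fix $r,\delta$, and take $\ez$ from Theorem \ref{main}. Let
$\kappa>0$ be small and $n=\lfloor\kappa N\rfloor$. By differentiability, the
values of $\phi_N(x_N+\cdot)$ on $\partial B_n$ satisfy \eqref{flat}, with $n$ in
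place of $N$, with probability tending to one. Condition on them and apply
Theorem \ref{main}.
\end{proof}

\section{The flux of a surface and its duality with the slope}

We start with a discrete Pr\'ekopa--Leindler inequality. For $n=2$ it is due to
Klartag and Lehec \cite{KL}; see also \cite{HKS}. Our proof follows the transport
method of Gozlan, Roberto, Samson and Tetali \cite{GRST}. Integer parts, and the
addition of $j$, are taken coordinatewise.

\begin{lem}\label{PL}
Let $f_1,\dots,f_n,h_0,\dots,h_{n-1}:\Z^d\to[0,\infty)$ be summable and satisfy
$$\prod_{i=1}^nf_i(x_i)\le\prod_{j=0}^{n-1}
h_j\Big(\Big\lfloor\frac{x_1+\dots+x_n+j}n\Big\rfloor\Big)
\quad\text{for all }x_1,\dots,x_n\in\Z^d.$$
Then $\prod_i\sum f_i\le\prod_j\sum h_j$.
\end{lem}

\begin{proof}
We may assume that each $f_i$ is nonzero and finitely supported. Summing over one
coordinate at a time reduces the claim to $d=1$. Let $X_i:(0,1)\to\Z$ be
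nondecreasing, with law proportional to $f_i$ under Lebesgue measure. Put
$S=\sum X_i$ and $Y_j=\lfloor(S+j)/n\rfloor$. With $\Ent$ denoting Shannon
entropy, Jensen's inequality gives
$$\log\sum f_i=\mathbb E\log f_i(X_i)+\Ent X_i,\qquad
\log\sum h_j\ge\mathbb E\log h_j(Y_j)+\Ent Y_j.$$
So it suffices to show that $\sum\Ent X_i\le\sum\Ent Y_j$. For $a<a'$ we have
\begin{equation}\label{jumps}
\#\{j:Y_j(a)\ne Y_j(a')\}=\min\{n,S(a')-S(a)\}\ge\#\{i:X_i(a)\ne X_i(a')\}.
\end{equation}
If a nondecreasing step function $X$ has steps of lengths $l_m$, then the set
$\{a\in(0,1-s):X(a)=X(a+s)\}$ has measure $\sum_m(l_m-s)_+$, and
$$\int_\delta^1\sum_m(l_m-s)_+\,\frac{ds}s=-\Ent X+\log\frac1\delta-1+O(\delta).$$
Apply this to all $X_i$ and $Y_j$, use \eqref{jumps}, and let $\delta\to0$.
\end{proof}

A \emph{form} is an antisymmetric function on the oriented edges of $B_N$. We
write $\langle J,\alpha\rangle=\sum_eJ(e)\alpha(e)$ and
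$H(\alpha)=\sum_eV(\alpha(e))$, counting each edge once. For an integer-valued
form $\alpha$ and fixed boundary values $b$, let
$$Z(\alpha)=\sum_{\phi=b\text{ on }\partial B_N}e^{-H(\nabla\phi+\alpha)}.$$

\begin{lem}\label{flux}
There is a real form $J$, called a flux of $b$, such that
\begin{equation}\label{support}
Z(\alpha)\le Z(0)\,e^{-\langle J,\alpha\rangle}
\quad\text{for every integer-valued form }\alpha.
\end{equation}
Moreover, $\langle J,\nabla f\rangle=0$ for every real $f$ vanishing on
$\partial B_N$.
\end{lem}

\begin{proof}
Let $\alpha_1+\dots+\alpha_n=0$. Given $\phi_1,\dots,\phi_n$ with boundary values
$b$, put $S=\sum\phi_i$ and $\tilde\phi_j=\lfloor(S+j)/n\rfloor$ for $0\le j<n$.
These functions have boundary values $b$. On each edge their increments differ
from one another by at most one, and add up to
$\nabla S=\sum_i(\nabla\phi_i+\alpha_i)$. By convexity,
$\sum_jH(\nabla\tilde\phi_j)\le\sum_iH(\nabla\phi_i+\alpha_i)$. Lemma \ref{PL}
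yields $\prod_iZ(\alpha_i)\le Z(0)^n$.

Thus $F(\alpha)=\log(Z(0)/Z(\alpha))$ satisfies $\sum a_iF(\alpha_i)\ge0$
whenever $\sum a_i\alpha_i=0$ with integers $a_i\ge0$. Since these relations form
a rational cone, the same holds for real $a_i\ge0$. By Farkas' lemma, any finite
set of the inequalities $\langle J,\alpha\rangle\le F(\alpha)$ has a solution.
Those in which $\alpha$ is $\pm1$ on one edge and zero elsewhere confine $J$ to a
compact set. So all the inequalities have a common solution. The last assertion
follows from $Z(\pm\nabla\mathbf 1_{\{x\}})=Z(0)$ for $x\in B_{N-1}$.
\end{proof}

On the macroscopic scale, the flux is a subgradient of the surface tension.

\begin{lem}\label{limit}
Let $b_N$ be $p$-flat, with fluxes $J_N$. For every compact
$E\subset(-1,1)^2$,
\begin{equation}\label{bound}
\limsup_{N\to\infty}N^{-2}\sum_{\dist(e,NE)\le2}|J_N(e)|\le C|E|,
\end{equation}
where $C$ depends only on $V$ and $p$. Along a subsequence the vector measures
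$$N^{-2}\sum_x\big(J_N(x,x+\mathbf e_1),J_N(x,x+\mathbf e_2)\big)\,\delta_{x/N}$$
converge locally weakly in $(-1,1)^2$ to $j\,dx$, where $j$ is bounded and, for
each $\xi\in\R^2$,
\begin{equation}\label{subgradient}
j\cdot(\xi-p)\le\sigma(\xi)-\sigma(p)\quad\text{almost everywhere}.
\end{equation}
\end{lem}

\begin{proof}
Let $D=\{x\in\Z^2:\dist(x,NE)\le3\}$. We first prove that
\begin{equation}\label{pin}
\liminf_{N\to\infty}N^{-2}\log P_N^{b_N}(\phi=\ell_p\text{ on }D)\ge-C|E|.
\end{equation}
Let $h$ be the graph distance to $D$. Let $\phi^*$ be the pointwise median
$\med(\ell_p-h,\phi,\ell_p+h)$, which equals $\ell_p$ on $D$, and put
$f=\phi-\phi^*$. Fix a small $\kappa>0$. By Lemma \ref{cont}, for large $N$ the
function $f$ is supported in $D'=\{h\le\kappa N\}$ with probability at least
$1/2$.

An increment of a median lies between the smallest and the largest increment of
its three arguments. So on each edge either $|\nabla\phi^*|\le|p|+2$, or
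$\nabla\phi^*$ lies between $0$ and $\nabla\phi$. In the latter case
$V(\nabla\phi)\ge V(\nabla\phi^*)+V(\nabla f)$ by convexity. In both cases
$V(\nabla\phi)\ge V(\nabla\phi^*)+\gamma_0|\nabla f|-C$. When $f$ is supported in
$D'$, it follows that
$$H(\nabla\phi)\ge H(\nabla\phi^*)+\gamma_0\sum_e|\nabla f(e)|-C|D'|.$$
Such an $f$ is determined by the numbers $f(x)-f(x-\mathbf e_1)$, $x\in D'$.
Summing over $f$ and $\phi^*$ gives
$1/2\le e^{C|D'|}P_N^{b_N}(\phi=\ell_p\text{ on }D)$. Let $N\to\infty$ and then
$\kappa\to0$ to obtain \eqref{pin}.

Take $\alpha=\operatorname{sign}J_N$ on the edges of $D$ and $\alpha=0$
elsewhere. Then
$Z(\alpha)/Z(0)\ge e^{-C|D|}P_N^{b_N}(\phi=\ell_p\text{ on }D)$, so
\eqref{bound} follows from \eqref{support} and \eqref{pin}. The estimate
\eqref{bound} gives the convergent subsequence and the boundedness of $j$. It
also shows that no mass concentrates on line segments.

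Let $T\subset(-1,1)^2$ be a closed square with sides parallel to the axes, and
let $Q$ be a lattice square whose sides are within distance $2$ of those of $NT$.
Take $\alpha=\nabla(\ell_\xi-\ell_p)$ on the edges of $Q$ and $\alpha=0$
elsewhere. Restricting the sum $Z(\alpha)$ to $\phi=\ell_p$ on $\partial Q$ gives
$$\frac{Z(\alpha)}{Z(0)}\ge P_N^{b_N}(\phi=\ell_p\text{ on }\partial Q)\,
\frac{Z_Q^{\ell_\xi}}{Z_Q^{\ell_p}}.$$
By \eqref{support}, \eqref{pin} with $E=\partial T$, and Theorem \ref{sheffield},
$$\langle J_N,\alpha\rangle\le N^2|T|(\sigma(\xi)-\sigma(p))+o(N^2).$$
Write $\ell_\xi-\ell_p=(\xi-p)\cdot x+f_0$ with $|f_0|\le1$. Since
$\langle J_N,\nabla(f_0\mathbf 1_Q)\rangle=0$, the contribution of $f_0$ to
$\langle J_N,\alpha\rangle$ is at most the sum of $|J_N|$ over the edges leaving
$Q$. This is $o(N^2)$ by \eqref{bound}. Hence
$\int_Tj\cdot(\xi-p)\,dx\le|T|(\sigma(\xi)-\sigma(p))$, and
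\eqref{subgradient} follows because $T$ is arbitrary.
\end{proof}

\section{Proofs of Lemmas \ref{contour} and \ref{thin}}

We use the following theorem of Sheffield \cite{S}, in the form given in
\cite[Theorem 1.5]{DRT}: a translation invariant, positively associated bond
percolation on $\Z^2$ cannot almost surely have both exactly one infinite cluster
and exactly one infinite dual cluster. Lemma \ref{contour} is close to the
results of \cite[Chapters 8 and 9]{S}, and we derive it from those already
quoted.

\begin{proof}[Proof of Lemma \ref{contour}]
By symmetry it suffices to treat upper clusters. The measure
$\mu_p\otimes\mu_p$, including the variables $u_e$, is a product of tail trivial
measures and so is tail trivial. Hence the level $c^+$ in \eqref{levels} is
almost surely $-\infty$, almost surely finite, or almost surely $+\infty$. In the
first case there is nothing to prove. Since $V$ is finite, changing $\phi$ in a
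box takes events of positive probability to events of positive probability.

Suppose that $c^+$ is finite. Fix $k\ge0$, and let $\omega$ be the set of upper
$(c^+-k)$-bonds. This percolation is translation invariant and ergodic. The level
$c^+$ is determined by the configuration outside any box. So, by (P2) and
\eqref{monotone}, increasing local functions of $\omega$ are positively
correlated given the configuration outside a large box. By tail triviality they
are also positively correlated unconditionally.

Raising $\phi$ by a large constant in a box puts all edges of the box in $\omega$
and removes no edge. Lowering it removes all edges of the box and adds none. The
argument of Burton and Keane \cite{BK} therefore shows that $\omega$ and its dual
each have at most one infinite cluster. As $\omega$ has one, the dual has none.
An infinite component of the complement of the infinite cluster would be bounded
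by an infinite dual path. This proves the lemma in this case.

It remains to exclude $c^+=+\infty$. We split the boundary of a box into arcs, as
in Zhang's argument and in \cite{GHZ}. Normalize $\zeta(0)=0$. Then $\zeta$ is
positively associated and has the same law as $-\zeta$, and $\{\zeta>0\}$ has an
infinite component. Choose $R$ so that $B_R$ meets such a component with
probability at least $1-24^{-6}$. For $n>R$ and $I\subset\partial B_n$, let
$$\Lambda(I)=-\log\mathbb P\big(B_R\text{ is not joined to }I\text{ in }
\{\zeta>0\}\cap B_n\big).$$
By positive association $\Lambda$ is subadditive. It is at most $\log2$ on single
vertices, and $\Lambda(\partial B_n)\ge6\log24$. We can thus choose, one after
the other, six disjoint arcs with $\log12\le\Lambda<\log24$. With probability at
least $1/2$ they are joined to $B_R$ alternately in $\{\zeta>0\}$ and in
$\{\zeta<0\}$. Then three different components of
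$\{\zeta>0\}\cap(B_n\setminus B_R)$ cross the annulus.

Let $n\to\infty$, and then raise $\phi$ in $B_R$. We find that the origin is a
branch point with positive probability. Here $x$ is a \emph{branch point} if, for
some $c$, the box $x+B_R$ lies in $\{\zeta>c\}$ and is adjacent to three infinite
components of $\{\zeta>c\}\setminus(x+B_R)$. For each $c$, the counting argument
of \cite{BK} allows at most $Cn$ such points in $B_n$. The level $c$ must lie
between the minimum and the maximum of $\zeta$ on $B_{n+R+1}$, which leaves
$o(n)$ values in probability, by Lemma \ref{cont}. So the expected number of
branch points in $B_n$ is $o(n^2)$, contradicting translation invariance.
\end{proof}

For Lemma \ref{thin} we bound the probability of an oriented level line by the
flux across it.

\begin{lem}\label{line}
Let $b,b'$ have fluxes $J,J'$. Let $Q\subset B_{N-1}$ be a lattice rectangle,
$A\subset\partial Q$ and $c\in\Z$. Let $\mathcal R(A,c)$ be the event that there
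is $R\subset Q$ with $R\cap\partial Q=A$ and
$$\zeta(x)>c\ge\zeta(y)\quad\text{whenever }x\in Q\setminus R
\text{ is adjacent to }y\in R.$$
Let $\alpha_A=\nabla\mathbf 1_A$ on the edges of $Q$ and $\alpha_A=0$ elsewhere.
Then
$$(P_N^b\otimes P_N^{b'})(\mathcal R(A,c))\le e^{-\langle J-J',\alpha_A\rangle}.$$
\end{lem}

\begin{proof}
We form clusters with the edges of $Q$ only. On $\mathcal R(A,c)$, let $X$ be the
union of the $(c+1)$-clusters meeting $\partial Q\setminus A$, and let $Y$ be the
union of the $c$-clusters meeting $A$. An edge between $Q\setminus R$ and $R$ is
a bond at neither level. So $X\subset Q\setminus R$ and $Y\subset R$. Put
$M=Q\setminus(X\cup Y)$, and define on $Q$
$$(\tilde\phi,\tilde\psi)=
\begin{cases}
(\phi,\psi)&\text{on }X,\\
(\psi+c+1,\ \phi-c-1)&\text{on }M,\\
(\phi+1,\ \psi-1)&\text{on }Y.
\end{cases}$$
We keep $t$. The sum of the two surfaces, and hence each $g_e$, is unchanged. The
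difference $\tilde\zeta=\tilde\phi-\tilde\psi$ satisfies
$|\nabla\tilde\zeta|=|\nabla\zeta|$ inside each of the three sets, and
$$|\tilde\zeta-c-1|=|\zeta-c-1|\ \text{ on }X\cup M,\qquad
|\tilde\zeta-c-2|=|\zeta-c|\ \text{ on }M\cup Y.$$
If $x\in X$ is adjacent to $y\in Y$, then $\zeta(x)\ge c+1$ and $\zeta(y)\le c$,
so
$$|\tilde\zeta(x)-a|+|\tilde\zeta(y)-a|\le\zeta(x)-\zeta(y)
\quad\text{for }a=c+1\text{ and }a=c+2.$$
It follows that no edge of $Q$ leaving $X$ is a $(c+1)$-bond of the new
configuration, and no edge of $Q$ leaving $Y$ is a $(c+2)$-bond. In particular
the constraints \eqref{uniform} still hold on $Q$. Moreover, $X$ is the union of
the new $(c+1)$-clusters meeting $\partial Q\setminus A$, and $Y$ is the union of
the new $(c+2)$-clusters meeting $A$. So the map is injective.

Let $(\hat\phi,\hat\psi)$ equal $(\tilde\phi-\mathbf 1_A,\tilde\psi+\mathbf 1_A)$
on $Q$ and $(\phi,\psi)$ elsewhere. This pair agrees with $(\phi,\psi)$ on
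$\partial Q$, and
$$t_e<w(\nabla\hat\phi(e)+\alpha_A(e))\,w(\nabla\hat\psi(e)-\alpha_A(e))
\quad\text{for all }e\subset B_N.$$
The set of all such triples has measure $Z(\alpha_A)Z'(-\alpha_A)$, where $Z'$
refers to $b'$. Divide by $Z(0)Z'(0)$ and apply \eqref{support}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{thin}]
We may pass to subsequences. By the symmetries of the lattice we may assume that
$v_1\ge|v_2|$. A component as in the lemma then reaches $\{|x_2|>N/2\}$, and we
need only treat the case where it reaches $\{x_2>N/2\}$.

Let $J_N,J_N'$ be fluxes of $b_N,b_N'$, with limits $j,j'$ as in Lemma
\ref{limit}, and put $K=J_N-J_N'$. Add the inequalities \eqref{subgradient} for
$j$ and $j'$ with $\xi=(p+q)/2$. By strict convexity,
\begin{equation}\label{gap}
(j-j')\cdot v\ge\gamma:=\frac{2\,(\sigma(p)+\sigma(q)-2\sigma(\xi))}{|p-q|}>0
\quad\text{almost everywhere}.
\end{equation}

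Fix $0<\kappa<1/10$; the constants $C$ below do not depend on $\kappa$. By
\eqref{bound} and averaging, there are integers $y_1\in[N/8,N/4]$ and
$y_2\in[3N/8,N/2]$ such that
\begin{equation}\label{ends}
\sum_{e\cap W\ne\emptyset}|K(e)|\le C\kappa N,\qquad
W=\{x\in\Z^2:x_2\in\{y_1,y_2\},\ |v\cdot x|\le\kappa N\}.
\end{equation}
We may assume that $y_1/N$ and $y_2/N$ converge. Set
$$Q=\{x\in\Z^2:|x_1|\le3N/4,\ y_1\le x_2\le y_2\},\qquad
f(x)=\med\Big(0,\ \frac12+\frac{v\cdot x}{2\kappa N},\ 1\Big).$$
In $Q$, the function $f$ has gradient $v/(2\kappa N)$ on a parallelogram of area
at least $\kappa N^2/4$, and is constant on either side of it. So \eqref{gap} and
Lemma \ref{limit} give
\begin{equation}\label{across}
\sum_{e\subset Q}K(e)\nabla f(e)\ge\frac{\gamma N}8-o(N).
\end{equation}

Call $A\subset\partial Q$ \emph{admissible} if it contains every point of
$\partial Q$ with $v\cdot x>\ez_NN$ and no point with $v\cdot x<-\ez_NN$. There
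are $e^{o(N)}$ admissible sets. For each of them, and for large $N$,
$\mathbf 1_A-f$ vanishes on $\partial Q\setminus W$. Since
$\langle K,\nabla((\mathbf 1_A-f)\mathbf 1_Q)\rangle=0$, \eqref{ends} shows that
$\langle K,\alpha_A\rangle$ differs from the left hand side of \eqref{across} by
at most $C\kappa N$. Choosing $\kappa$ small, we obtain
$\langle K,\alpha_A\rangle\ge\gamma N/16$ for all admissible $A$ and all
large $N$.

Suppose that a component as in the lemma exists. It contains a component $S$ of
$\{\zeta>c\}\cap Q$ which joins the bottom of $Q$ to its top. Let $R$ be the
component of $Q\setminus S$ containing the right side of $Q$. Every edge from
$Q\setminus R$ to $R$ starts in $S$ and ends in $\{\zeta\le c\}$. Since $S$ lies
in the strip and separates the left side of $Q$ from the right side, the set
$A=R\cap\partial Q$ is admissible. Thus $\mathcal R(A,c)$ occurs. By Lemma
\ref{cont}, only levels $|c|\le CN$ are possible, except on an event of
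probability $o(1)$. By Lemma \ref{line}, the probability in question is at most
$$CN\,e^{o(N)}e^{-\gamma N/16}+o(1),$$
which tends to zero.
\end{proof}

\end{document}
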